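\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\Ll}{\langle}
\newcommand{\Rr}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\var}{\mathrm{var}}

\begin{document}
\title[Dissipation threshold for the strong Feller property]
{The dissipation threshold for the strong Feller property of 2D fractional
Navier--Stokes equations driven by finitely many modes}
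\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the 2D vorticity equation with dissipation $\nu(-\Delta)^{\alpha/2}$,
$0\le\alpha\le2$, and a hypoelliptic white noise on finitely many Fourier modes is
strong Feller if and only if $\alpha>1$. At $\alpha=1$ the property fails at every
time, even in analytic topologies. For $\alpha<1$ there is a continuum of disjoint
dense invariant sets, which rules out mixing in total variation. Conversely, a
dissipation exceeding first order by the factor $\log^a|k|$, $a>2$, already gives
the strong Feller property and exponential mixing in total variation.
\end{abstract}
\maketitle

\section{Introduction}

The strong Feller property is the classical route to the ergodicity of an SPDE,
and it usually leads to convergence in total variation. For fluid and related
equations it is known when the noise acts on all Fourier modes (\cite{FM95}), or
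on all but finitely many of them (\cite{EH01}, \cite{RX11}, \cite{ADX12}). To
treat a noise with finitely many modes, Hairer and Mattingly (\cite{HM06},
\cite{HM11}) introduced the weaker asymptotic strong Feller property. With this
tool Constantin, Glatt-Holtz and Vicol (\cite{CGV14}) proved unique ergodicity of
the 2D equation with dissipation of any order $\alpha>0$, provided that
sufficiently many modes are forced; see also \cite{PHZ20}, \cite{LX26b}. These
works leave open whether the strong Feller property is really false for such
equations, or only hard to prove. The counterexamples in \cite{HM06} are linear or
have a decoupled component, and for linear equations the property is equivalent to
null controllability (\cite{DPZ96}, \cite{LX26a}).

In this paper we answer the question for the whole range $0\le\alpha\le2$. Both
possibilities occur, and \emph{the threshold is $\alpha=1$}. Neither global
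well-posedness nor the ergodic theorem of \cite{CGV14} sees this threshold. In
particular, for $0<\alpha<1$ the uniquely ergodic systems of \cite{CGV14} have a
dense set of initial data whose transition probabilities are singular to the
invariant measure at all times. We have not found either half of the dichotomy in
the published literature for any $\alpha>0$.

For $\alpha\le1$ the obstruction is that regularity travels \emph{backward} in
time, whatever the noise does. We use the weighted Fourier estimates of
\cite{FT89} and \cite{LO97}. For the Euler equation the persistence of
analyticity is classical (\cite{BB77}), and the lack of exact controllability by
finitely many modes was proved in \cite{Sh08}. What we have to add is the control
of the anti-dissipation in the reversed equation. When $\alpha<1$, this shows that
the Gevrey index of a solution is a conserved quantity. When $\alpha=1$, it shows
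that the radius of analyticity of a small solution moves with finite speed.

For $\alpha>1$ we split the dynamics into low and high frequencies, as in
\cite{EH01} and \cite{ADX12}, and use a Malliavin matrix for the low ones only.
The high modes are not forced, so we let the dissipation act on them and send the
splitting frequency $N$ to infinity within a finite time. This is the scheme of
Lebeau and Robbiano (\cite{LR95}), applied to the regularized control of
\cite{HM06}. To reach the threshold, the modes $|k|\le N$ must be controlled at
the nearly optimal cost $e^{CN\log N}$. Arguments of Norris type (\cite{MP06},
\cite{HM11}) lose a power at each Lie bracket and are far from this bound. We
produce all the brackets at once by short controls, as in \cite{AS06} and
\cite{GHM18}, and pass from these controls to Brownian paths by analytic
continuation in two scaling parameters. In this way a power is lost only twice.
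The non-adapted shift of the noise is handled by a change of variables, a device
also used in \cite{KNS20} and \cite{LLL26}.

Let us comment on the scope of the result. The value $\alpha=1$ is also the
threshold for null controllability of the linear fractional heat equation
(\cite{MZ06}, \cite{Mi06}, \cite{Ko20}). Here, however, the linear part is not
controllable for any $\alpha$, since the unforced modes are reached only through
the nonlinearity. Two borderline questions are not settled below: whether
convergence in total variation as $t\to\infty$ can hold at $\alpha=1$, and what
happens for dissipations strictly between $|k|$ and $|k|\log^{2+}|k|$.

Section \ref{s:main} contains the assumptions and the main results (Theorems
\ref{t:main}, \ref{t:weak} and \ref{t:strong}). Section \ref{s:gev} gives the
deterministic estimates for $\alpha\le1$. Section \ref{s:step} proves the key
estimate for strong dissipation, using a bound on the Malliavin matrix which is
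established in Section \ref{s:mal}. The main theorems are proved in Section
\ref{s:proof}, and the technical lemmas in the last section.

\section{Preliminaries and main results}\label{s:main}

\subsection{Notations and assumptions}
Let $\T^2=\R^2/2\pi\Z^2$, $\Z^2_*=\Z^2\setminus\{0\}$ and
$e_k(\mathsf y)=e^{ik\cdot\mathsf y}$. For $f=\sum_{k\in\Z^2_*}f_ke_k$ we write
\[
\Ll f,g\Rr=\sum_kf_k\bar g_k,\qquad \|f\|_s^2=\sum_k|k|^{2s}|f_k|^2,\qquad
\|f\|=\|f\|_0 .
\]
The phase space $H$ consists of the real mean-zero functions with
$\|f\|_3<\infty$. We study
\begin{equation}\label{e:spde}
d\omega+[A\omega+B(\omega,\omega)]\,dt=Q\,dW_t,\qquad\omega_0=x\in H,
\end{equation}
where
\begin{itemize}
\item $Ae_k=m(|k|)e_k$ for a given symbol $m$.
\item $B(f,g)=(\nabla^\perp\Delta^{-1}f)\cdot\nabla g$, and
$\tilde B(f,g)=B(f,g)+B(g,f)$. Thus
\begin{equation}\label{e:b}
B(e_j,e_l)=b(j,l)e_{j+l},\qquad b(j,l)=\frac{j^\perp\cdot l}{|j|^2},\qquad
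|b(j,l)|\le\frac{\min\{|l|,|j+l|\}}{|j|}.
\end{equation}
\item $W$ is a standard Brownian motion in $\R^{\cZ}$, where
$\cZ=-\cZ\subset\Z^2_*$ is a finite set with $d$ elements, and
$Qw=\sum_{j\in\cZ}w_jg_j$. For each pair $\pm j$, the functions $g_j$ and $g_{-j}$
are nonzero real multiples of $\cos(j\cdot\mathsf y)$ and $\sin(j\cdot\mathsf y)$.
In particular $B(g_j,g_j)=0$.
\end{itemize}

\begin{assumption}[H\"ormander's condition]\label{a:Q}
The set $\cZ$ generates the group $\Z^2$ and contains two elements of different
lengths.
\end{assumption}

This is the condition of \cite{HM06}; an example is $\cZ=\{\pm(1,0),\pm(1,1)\}$.

\begin{assumption}[Dissipation]\label{a:m}
One of the following holds.
\begin{itemize}
\item[(D1)] $m(\rho)=\nu\rho^\alpha$ with $\nu>0$ and $0\le\alpha\le1$.
\item[(D2)] $m:[1,\infty)\to(0,\infty)$ is continuous and nondecreasing,
$m(\rho)\le C\rho^2$, and
\[
\int_1^\infty\frac{\log\rho}{m(\rho)}\,d\rho<\infty .
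\]
\end{itemize}
\end{assumption}

Condition (D2) holds for $\nu\rho^\alpha$ with $1<\alpha\le2$, and for
$\nu\rho\log^a(1+\rho)$ with $a>2$. It implies $m(\rho)/\rho\to\infty$ and
$\sum_N\log N/m(N)<\infty$.

We also need the following notations.
\begin{itemize}
\item A \emph{weight} is a concave nondecreasing function $\Phi=\Phi(\rho)$ on
$[0,\infty)$ with $\Phi(0)=0$. Weights are subadditive. We set
$|f|_\Phi=\sum_ke^{\Phi(|k|)}|f_k|$, and write $|f|_r$ when $\Phi=r\rho$. Note that
$\|f\|\le|f|_0\le C\|f\|_{5/4}$.
\item For $0<\beta\le1$, $G^\beta$ is the set of $f\in H$ with
$|f|_{r\rho^\beta}<\infty$ for some $r>0$. So $G^1$ consists of the analytic
functions. We put
\[
H_\beta=\{f:\ f\in G^b\text{ for all }0<b<\beta,\quad
f\notin G^b\text{ for all }\beta<b\le1\}.
\]
\item $\pi_N$ is the projection onto the modes $|k|\le N$.
\item Paths $w$ are continuous, $w_0=0$, and $\|w\|_{[0,T]}=\sup_{t\le T}|w_t|$.
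\item $\|\mu-\mu'\|_{\var}=\sup_\Gamma|\mu(\Gamma)-\mu'(\Gamma)|$.
\end{itemize}

Equation \eqref{e:spde} is solved pathwise. For a path $w$ put $v=\omega-Qw$, so
that
\begin{equation}\label{e:v}
\partial_tv+A\omega+B(\omega,\omega)=0,\qquad v_0=x .
\end{equation}
This equation has a unique solution $\omega_t=S_t(x,w)$ in $C([0,\infty);H)$. The
argument is classical (\cite{MB02}, and \cite[Proposition 1.1]{CGV14}): one
constructs a local solution by the energy method and continues it by the
Beale--Kato--Majda criterion. The required bound in $L^1_{loc}L^\infty$ comes from
the maximum principle (\cite{CC04}) under (D1), and from Lemma \ref{l:energy}
under (D2). Since $|\Ll B(\xi,\omega),\xi\Rr|\le C\|\omega\|_3\|\xi\|^2$, we have
\begin{equation}\label{e:L2}
\|S_t(y,w)-S_t(x,w)\|\le C(t,x,w)\,\|y-x\|,\qquad x,y\in H .
\end{equation}
We denote by $P_t\phi(x)=\E\,\phi(S_t(x,W))$ the Markov semigroup, and by
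$P_t(x,\cdot)$ its kernel. Recall that $P_t$ is strong Feller if $P_t\phi$ is
continuous for every bounded Borel function $\phi$.

\subsection{Main results}
The three theorems below are proved in Section \ref{s:proof}.

\begin{thm}\label{t:main}
Let $m(\rho)=\nu\rho^\alpha$ with $\nu>0$ and $0\le\alpha\le2$, and let Assumption
\ref{a:Q} hold. The following are equivalent.
\begin{enumerate}
\item $P_t$ is strong Feller for some $t>0$.
\item For all $t>0$, the map $x\mapsto P_t(x,\cdot)$ is continuous in total
variation.
\item $\alpha>1$.
\end{enumerate}
\end{thm}

Each side of the threshold has a more precise form.

\begin{thm}\label{t:weak}
Assume {\rm(D1)}, and let $\cZ$ be arbitrary.
\begin{enumerate}
\item Let $T>0$, and let $f\in G^1$ satisfy $|f|_{R_1}=\infty$ for some $R_1>0$.
Then there is a closed set $\cK\subset H$ such that
\[
\limsup_{\e\downarrow0}P_T(\e f,\cK)<P_T(0,\cK).
\]
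\item If $\alpha<1$, the sets $H_\beta$, $\alpha<\beta\le1$, are disjoint, dense and
Borel, and $S_t(H_\beta,w)\subset H_\beta$ for all $t$ and $w$. Consequently
$P_t\mathbf 1_{H_\beta}$ is nowhere continuous. Moreover, for any probability
measure $\mu$ and all but countably many $\beta\in(\alpha,1]$,
\[
\|P_t(x,\cdot)-\mu\|_{\var}=1\qquad\text{for all }x\in H_\beta,\ t\ge0 .
\]
\end{enumerate}
\end{thm}

\begin{rem}
In (1) the radius of analyticity of $f$ may be any finite number. So the strong
Feller property cannot be restored by passing to a Sobolev, Gevrey or analytic
phase space.
\end{rem}

\begin{thm}\label{t:strong}
Assume {\rm(D2)} and Assumption \ref{a:Q}. For every $t>0$ the map
$x\mapsto P_t(x,\cdot)$ is continuous from $(H,|\cdot|_0)$ to the total variation
distance. There is a unique invariant measure $\mu$, and for some $C,c>0$
\begin{equation}\label{e:mix}
\|P_t(x,\cdot)-\mu\|_{\var}\le Ce^{-ct}(1+\|x\|^2),\qquad x\in H,\ t\ge0 .
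\end{equation}
\end{thm}

\subsection{A priori estimates and Galerkin approximation}
In this subsection we assume (D2). For $M\ge\max_{j\in\cZ}|j|$, let
$\omega^M_t=S^M_t(x,w)$ be the solution of \eqref{e:v} in $H^M:=\pi_MH$ with $B$
replaced by $\pi_MB$ and $x$ by $\pi_Mx$. It is global by the energy estimate.
Put
\[
c_0=\inf_{\rho\ge1}\frac{m(\rho)}{2\rho}>0,\qquad
\vartheta(t)=\int_0^t\sup_{\rho\ge1}\rho e^{-sm(\rho)/2}\,ds .
\]
The next two lemmas are proved in Section \ref{ss:tech}.

\begin{lem}\label{l:energy}
Let $\|w\|_{[0,T]}\le\eta$. On $[0,T]$ we have
\begin{equation}\label{e:en0}
\tfrac d{dt}\|v\|^2\le-2m(1)\|v\|^2+C\eta(1+\eta)(1+\|v\|^2).
\end{equation}
On any subinterval where $\eta+\|v\|\le K$, we have
\begin{equation}\label{e:en1}
\tfrac d{dt}\|v\|_1^2+\|v\|_{3/2}^2\le C(K).
\end{equation}
\end{lem}

\begin{lem}\label{l:local}
We have $\vartheta(t)\to0$ as $t\to0$. For $R\ge1$ there are $t_R\in(0,1]$ and
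$C_R\ge R$ with the following properties, for all $r\in[0,1]$, $t\le t_R$ and all
$M$ as above. The maps $S_t$ and $S^M_t$ extend holomorphically, with values in
the space normed by $|\cdot|_0$, to the complex ball
$\{|x|_r<2R,\ \|w\|_{[0,t]}<3\}$. On this ball,
\begin{gather}
|S_t|_{r+c_0t}+|S^M_t|_{r+c_0t}\le C_R,\qquad
|S_t|_0\le C_R(|x|_0+\|w\|_{[0,t]}),\label{e:loc1}\\
|S_t-S^M_t|_0\le C_Re^{-rM},\label{e:loc2}\\
|D_xS_t\,\xi-e^{-tA}\xi|_0\le C_R\vartheta(t)|\xi|_0 .\label{e:loc3}
\end{gather}
\end{lem}

By Cauchy's estimates with $r=0$, the first two derivatives of $S_t$ and $S^M_t$
are bounded on $\{|x|_0\le\frac32R,\ \|w\|_{[0,t]}\le2\}$, uniformly in $M$ and
$t\le t_R$.

Let $J_t=D_xS^M_t$ be the Jacobian on $H^M$. Its inverse $U_t$ satisfies
\begin{equation}\label{e:U}
\partial_tU_t=U_t\big[A+\pi_M\tilde B(\omega^M_t,\cdot)\big],\qquad U_0=Id .
\end{equation}
On $H^M$ and its complexification, for either of the norms $\|\cdot\|$ and
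$|\cdot|_0$, \eqref{e:b} gives the operator bounds
\begin{equation}\label{e:op}
\|A\|\le CM^2,\qquad\|\pi_M\tilde B(f,\cdot)\|\le2M|f|_0 .
\end{equation}

\section{Backward propagation of regularity for $\alpha\le1$}\label{s:gev}

Throughout this section we assume (D1), and $\omega_t=S_t(x,w)$ for an arbitrary
path $w$. The main estimate is the following.

\begin{thm}\label{t:gev}
Let $T>0$.
\begin{enumerate}
\item If $0<\beta\le1$ and $x\in G^\beta$, then
$\sup_{t\le T}|\omega_t|_{r\rho^\beta}<\infty$ for some $r>0$.
\item If $\alpha<\beta'<\beta\le1$, $x\in G^{\beta'}$ and $\omega_T\in G^\beta$, then
$x\in G^\beta$.
\end{enumerate}
\end{thm}

For a weight $\Phi$ put $q(k)=|k|^2e^{\Phi(|k|)}$ and
$[f]_\Phi^2=\sum_kq(k)^2|f_k|^2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:tail}
\sum_{|k|>K}e^{\Phi(|k|)}|f_k|\le CK^{-1}[f]_\Phi .
\end{equation}
We need a commutator estimate, which is proved in Section \ref{ss:tech}.

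\begin{lem}\label{l:comm}
There is an absolute constant $C_0$ such that for all weights $\Phi$ and all real
$f,v$ with $[f]_\Phi+[\nabla v]_\Phi<\infty$,
\[
\Big|\sum_kq(k)^2B(f,v)_k\bar v_k\Big|\le
C_0|f|_\Phi\sum_k(1+\Phi(|k|))q(k)^2|v_k|^2+C_0|v|_\Phi[f]_\Phi[v]_\Phi .
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{t:gev}]
We treat both parts by one computation, and (1) is completed before it is used in
(2).

In case (1), let $\Phi^0=0$, $\sigma=0$, and work on the interval $I=[0,T]$. In
case (2), fix $\gamma\in(\alpha,\beta')$ and let $\Phi^0=\rho^\gamma$, $\sigma=1$. In
both cases
\[
\Lambda:=1+\sup_{t\le T}\big(|\omega_t|_{\Phi^0}+|v_t|_{\Phi^0}\big)<\infty ;
\]
in case (2) this follows from (1) applied to $\beta'$. Put
$\lambda=8C_0\Lambda+2e\nu$. In case (2), we take any $t_*\le T$ with
$\omega_{t_*}\in G^\beta$, replace $(v_t,\omega_t)$ by
$(v_{t_*-t},\omega_{t_*-t})$, and work on $I=[0,t_*\wedge\lambda^{-1}]$. This
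changes the sign of $A\omega+B(\omega,\omega)$ in \eqref{e:v}.

In both cases $v_0\in G^\beta$. Since $\gamma<\beta$, there is $r_0\in(0,1]$ with
$[v_0]_{\Phi^0+r_0\rho^\beta}<\infty$. For $0<r\le r_0$ and $L\ge1$ define
\[
\Phi_t=e^{-\lambda t}\big(\Phi^0+r\min\{\rho,L\}^\beta\big),\qquad
Y_t=[v_t]^2_{\Phi_t},\qquad X_t=|\omega_t|_{\Phi_t}+|v_t|_{\Phi_t}.
\]
The function $Y$ is finite and $C^1$, and $X$ is continuous. Indeed, in case (1)
the weight is bounded and $v\in C^1(I;H^2)\cap C(I;H^3)$. In case (2) the solution
obeys a uniform $G^{\beta'}$ bound, and $\gamma<\beta'$.

Write $B(\omega,\omega)=B(\omega,v)+B(\omega,Qw)$. As $Qw$ is a trigonometric
polynomial, $[B(\omega,Qw)]_{\Phi_t}\le C[\omega]_{\Phi_t}$. So Lemma \ref{l:comm}
gives
\[
\tfrac12Y_t'\le\sum_k\Big[(C_0X_t-\lambda)\Phi_t(|k|)+\sigma m(|k|)\Big]
q_t(k)^2|v_k|^2+C(1+X_t)(1+Y_t),
\]
where $C$ depends on $w$ but not on $r$ or $L$. In case (2) we have
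$m(\rho)\le\nu\rho^\gamma\le\frac\lambda2\Phi_t(\rho)$ for $\rho\ge1$ and $t\in I$.
Hence the square bracket is nonpositive as long as $X_t\le4\Lambda$. Up to the
first time at which this bound fails, Gronwall's lemma yields $Y_t\le Y_*$, with
$Y_*$ independent of $r\le r_0$ and of $L$. For such $t$, including $t=0$, and
for $K>\max_{j\in\cZ}|j|$, \eqref{e:tail} gives
\[
X_t\le e^{rK^\beta}\Lambda+CK^{-1}Y_*^{1/2}.
\]
Choose first $K$ so that the last term is at most $\Lambda$, and then $r$ so that
$e^{rK^\beta}\le2$. Then $X_t\le3\Lambda$, and by continuity this holds on all of
$I$. Letting $L\to\infty$, we obtain a uniform $G^\beta$ bound on $I$.

This proves (1). In case (2) we have shown that $\omega_{t_*}\in G^\beta$ implies
$\omega_t\in G^\beta$ for $(t_*-\lambda^{-1})\vee0\le t\le t_*$. Since $\lambda$ does
not depend on $t_*$, we reach $t=0$ from $t_*=T$ in finitely many steps.
\end{proof}

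Part (2) is void when $\alpha=1$. In that case we use the following statement
about small solutions.

\begin{prop}\label{p:small}
Let $\nu'=\nu+1$, $T>0$ and $R>\nu'T$. There is $\eta>0$ such that, if $x\in G^1$,
$\|w\|_{[0,T]}\le\eta$ and $\{t_0,t_1\}=\{0,T\}$, then
\[
|v_{t_0}|_R\le\tfrac14\quad\Longrightarrow\quad
|v_{t_1}|_{R-\nu'T}\le|v_{t_0}|_R+\tfrac1{16}.
\]
\end{prop}

\begin{proof}
Let $s=|t-t_0|$ be the new time variable. By Theorem \ref{t:gev}(1),
$\sup_t|v_t|_{r}<\infty$ for some $r>0$. Divide $[0,T]$ into equal intervals of
length $\Delta<r/(2\nu')$. On the first one use the weights
\[
\Phi_s=\nu'(\Delta-s)\rho+(R-\nu'\Delta)\min\{\rho,L\}\le R\rho .
\]
Then $X_s=|v_s|_{\Phi_s}$ is finite and Lipschitz in $s$. Put
$Z_s=\sum_k|k|e^{\Phi_s(|k|)}|v_k|$. From \eqref{e:b} and $m(\rho)\le\nu\rho$ we get,
for either direction of time,
\[
X_s'\le-\nu'Z_s+\nu Z_s+C\eta+(X_s+C\eta)(Z_s+C\eta),
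\]
with $C$ depending only on $R$, $\nu$ and $Q$. If $C\eta\le\frac12$, this gives
$X_s'\le2C\eta$ as long as $X_s\le\frac12$. Take $\eta$ so small that also
$2C\eta T\le\frac1{16}$. Letting $L\to\infty$, we find
$|v_\Delta|_{R-\nu'\Delta}\le|v_0|_R+2C\eta\Delta$. We repeat the argument on the
following intervals, lowering $R$ by $\nu'\Delta$ each time. The norms stay below
$\frac14+\frac1{16}<\frac12$, and the claim follows.
\end{proof}

\section{A one-step estimate for the semigroup $P_t$}\label{s:step}

In this section and the next we assume (D2) and Assumption \ref{a:Q}. For a large
integer $N$ we set
\[
M=N^2,\qquad\delta=M^{-7},\qquad\tau_N=\delta+\frac4{m(N)} .
\]
For a continuous $\phi:H\to[0,1]$ and $\e>0$ define
\[
\phi_\e(x)=\inf\{\phi(x+\xi):\ \xi\in H,\ |\xi|_0\le\e\}.
\]
This function is upper semicontinuous, hence Borel. The following estimate says
that a very small perturbation can be halved in time $\tau_N$.

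\begin{thm}\label{t:step}
Given $R\ge1$ and $r\in(0,1]$, there are $N_0$ and $C_*$ such that for all
$N\ge N_0$, $0<\e\le N^{-C_*N}$ and continuous $\phi:H\to[0,1]$,
\[
(P_{\tau_N}\phi)_\e(x)\ge P_{\tau_N}(\phi_{\e/2})(x)-3e^{-N}
\qquad\text{whenever }x\in H,\ |x|_r\le R .
\]
\end{thm}

For an integer $p$, divide $[0,\delta]$ into $p$ equal intervals. Let $E_p$ be the
space of paths $h$ which are affine on each of them and constant after time
$\delta$. It has dimension $dp$, and we give it the Cameron--Martin norm
$\|h\|_E=\|\dot h\|_{L^2}$, which dominates the supremum norm. Define
$\cA:E_p\to H^M$ and the \emph{Malliavin matrix} $\cM$ by
\begin{equation}\label{e:A}
\cA h=D_wS^M_\delta(x,w)h=\int_0^\delta J_\delta U_tQ\dot h_t\,dt,\qquad
\cM=\cA\cA^* .
\end{equation}
The proof of Theorem \ref{t:step} rests on two lemmas, which are proved in
Sections \ref{s:mal} and \ref{ss:tech} respectively.

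\begin{lem}\label{l:mal}
Given $R\ge1$, there is $C_2$ such that for all large $N$, with $K=N^{C_2N}$, the
following holds for some integer $p\le K$. If $|x|_0\le R$, then on
$\{\|W\|_{[0,\delta]}\le1\}$, outside an event of probability at most $e^{-N}$,
\begin{equation}\label{e:mal}
\|\pi_N\varphi\|^2\le16M^{-4}\|\varphi\|^2+K\Ll\cM\varphi,\varphi\Rr
\qquad\text{for all }\varphi\in H^M .
\end{equation}
\end{lem}

\begin{lem}\label{l:shift}
Let $\tau\ge\delta$ and $\mathcal O=\{w:\|w\|_{[0,\tau]}<2\}$. Let
$h:\mathcal O\to E_p$ be $C^1$. Suppose that $\|h\|_E\le a$ and that $Dh$,
restricted to $E_p$, has norm at most $a$, where $a\le\frac12$. Then for every
Borel function $F$ on paths with values in $[0,1]$,
\[
\E F(W)\ge\E\big[\mathbf 1_{\mathcal O}(W)F(W+h(W))\big]-3adp .
\]
\end{lem}

\begin{proof}[Proof of Theorem \ref{t:step}]
Write $\tau=\tau_N$, and fix $\xi\in H$ with $|\xi|_0\le\e$. Constants may depend on
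$R$ and $r$, and $o(1)$ refers to $N\to\infty$, uniformly in $x$, $\xi$ and $w$. Let
$\mathcal G$ be the set of paths with $\|w\|_{[0,\tau]}\le1$ for which \eqref{e:mal}
holds. Since $N\tau_N\to0$, Lemma \ref{l:mal} and the Gaussian tail bound give
$\PP(W\notin\mathcal G)\le2e^{-N}$ for large $N$.

\emph{The control.} Put $\kappa=16M^{-4}/K$, and for $w\in\mathcal O$ let
\[
h(w)=-\cA^*(\cM+\kappa)^{-1}\pi_N\xi .
\]
By Lemma \ref{l:local}, $\cA$ and $D_w\cA$ are bounded on $\mathcal O$, uniformly in
$N$. Hence
\begin{equation}\label{e:hb}
\|h\|_E+\|Dh\|\le C\kappa^{-2}|\xi|_0\le K_1|\xi|_0,\qquad K_1=N^{C_3N}.
\end{equation}
We choose $C_*$ so that $K_1^2\e\le1/N$ and $3K_1\e dp\le e^{-N}$.

Let $w\in\mathcal G$. For $f\in H^M$ and $\varphi=\kappa(\cM+\kappa)^{-1}f$,
\eqref{e:mal} gives
\[
\|\pi_N\varphi\|^2\le K\Ll(\cM+\kappa)\varphi,\varphi\Rr=K\kappa\Ll f,\varphi\Rr
\le16M^{-4}\|f\|^2 .
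\]
Taking adjoints, $\kappa(\cM+\kappa)^{-1}\pi_N$ has norm at most $4M^{-2}$. Now
$\cA h+\pi_N\xi=\kappa(\cM+\kappa)^{-1}\pi_N\xi$, and $|\cdot|_0\le3M\|\cdot\|$ on
$H^M$. Therefore
\begin{equation}\label{e:res}
|\cA h+\pi_N\xi|_0\le12M^{-1}|\xi|_0 .
\end{equation}

\emph{The low modes.} Let $\xi'=S_\delta(x+\xi,w+h)-S_\delta(x,w)$. By Taylor's
formula and \eqref{e:hb},
\[
|\xi'-D_xS_\delta\,\xi-D_wS_\delta\,h|_0\le CK_1^2|\xi|_0^2=o(1)|\xi|_0 .
\]
By \eqref{e:loc2} and Cauchy's estimate in $w$,
\[
|D_wS_\delta\,h-\cA h|_0\le Ce^{-rN^2}K_1|\xi|_0=o(1)|\xi|_0 .
\]
Also $|(e^{-\delta A}-Id)\pi_N\xi|_0\le C\delta N^2|\xi|_0$. Combining these bounds
with \eqref{e:loc3} and \eqref{e:res}, we obtain
\begin{equation}\label{e:low}
|\xi'-e^{-\delta A}(Id-\pi_N)\xi|_0=o(1)|\xi|_0 .
\end{equation}

\emph{The high modes.} On $[\delta,\tau]$ the paths $w$ and $w+h$ have the same
increments, which are bounded by $2$. Moreover $|S_\delta(x,w)|_0\le C_R$. We apply
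\eqref{e:loc3}, with $C_R$ in place of $R$, along the segment joining the two
states at time $\delta$. With \eqref{e:low} and $(\tau-\delta)m(N)=4$, this gives
\[
|S_\tau(x+\xi,w+h)-S_\tau(x,w)|_0\le(e^{-4}+o(1))|\xi|_0\le\e/2,
\qquad w\in\mathcal G .
\]

Finally, Lemma \ref{l:shift} with $F=\phi(S_\tau(x+\xi,\cdot))$ and $a=K_1\e$ yields
\[
P_\tau\phi(x+\xi)\ge\E\big[\mathbf 1_{\mathcal G}(W)\phi_{\e/2}(S_\tau(x,W))\big]
-e^{-N}\ge P_\tau(\phi_{\e/2})(x)-3e^{-N}.
\]
It remains to take the infimum over $\xi$.
\end{proof}

\section{The Malliavin matrix}\label{s:mal}

\subsection{H\"ormander's brackets}
By \eqref{e:b},
\[
\tilde B(e_j,e_l)=(j^\perp\cdot l)\big(|j|^{-2}-|l|^{-2}\big)e_{j+l}.
\]
A \emph{chain} of length $n$ is a sequence $k_0,\dots,k_n$ in $\Z^2_*$ with
$k_0\in\cZ$, such that each step $j=k_i-k_{i-1}$ belongs to $\cZ$, is not parallel
to $k_{i-1}$, and satisfies $|j|\ne|k_{i-1}|$. For such a step, the coefficient of
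$\tilde B(e_j,e_{k_{i-1}})$ has modulus at least a constant $c_1(\cZ)>0$, because
$|j|^2$ and $|k_{i-1}|^2$ are distinct integers. The next lemma is proved in
Section \ref{ss:chain}.

\begin{lem}\label{l:chain}
Every $k\in\Z^2_*$ is the endpoint of a chain of length at most $C|k|$.
\end{lem}

Let $L_j=\pi_M\tilde B(g_j,\cdot)$ for $j\in\cZ$.

\begin{lem}\label{l:word}
Let $N$ be large, and let $\psi\in H^M$ satisfy $\|\pi_N\psi\|\ge M^{-2}$. There are
$n\le CN$ and $j_0,\dots,j_n\in\cZ$ such that
\[
|\Ll L_{j_1}\cdots L_{j_n}g_{j_0},\psi\Rr|\ge e^{-CN}.
\]
\end{lem}

\begin{proof}
There is $k$ with $|k|\le N$ and $|\psi_k|\ge M^{-2}/(3N)$. Take a chain of length
$n\le CN$ ending at $k$, and apply to $e_{k_0}$ the operators
$\tilde B(e_j,\cdot)$ given by its steps. The result is $ce_k$ with
$|c|\ge c_1^n$. Each $e_j$, $j\in\cZ$, is a linear combination of $g_j$ and
$g_{-j}$ with bounded coefficients. Expanding, we write $ce_k$ as a combination of
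$2^{n+1}$ vectors $L_{j_1}\cdots L_{j_n}g_{j_0}$ with coefficients at most
$C^{n+1}$. The projections $\pi_M$ play no role, since all frequencies involved
are $O(N)$. One of these vectors has the required property.
\end{proof}

\subsection{Analytic continuation and proof of Lemma \ref{l:mal}}
We use a standard form of propagation of smallness from measurable sets (see for
instance \cite{AE13}). A proof is included in Section \ref{ss:tech}.

\begin{lem}\label{l:remez}
There are absolute constants $c,b>0$ with the following property. If $f$ is
holomorphic on $\{|\zeta|<6\}$, $|f|\le1$, and $\max_{|\zeta|\le1}|f|\ge a>0$, then
the set $\{\zeta\in[0,1]:|f(\zeta)|\le ca^b\}$ has measure less than $\frac14$.
\end{lem}

The following proposition is the central point of this section. Put
$\delta_0=M^{-10}$.

\begin{prop}\label{p:one}
Given $R\ge1$, there are $C_1$ and $p_0>0$ such that for all large $N$ the
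following holds. If $|x|_0\le R$, and $\psi\in H^M$ satisfies $\|\psi\|\le2$ and
$\|\pi_N\psi\|\ge M^{-2}$, then
\[
\PP\Big(\max_{j\in\cZ}\sup_{t\le\delta_0}|\Ll U_tg_j,\psi\Rr|\ge N^{-C_1N}\Big)
\ge p_0 .
\]
\end{prop}

\begin{proof}
Take $n,j_0,\dots,j_n$ from Lemma \ref{l:word}. We may assume $n\ge1$, since
otherwise $t=0$ does the job. Let $\theta\in\{\pm1\}^n$, to be chosen below. Define
a path $\chi:[0,1]\to\R^{\cZ}$ as follows. On $[\frac{i-1}n,\frac in]$ only its
coordinate $j_i$ is nonzero, and it equals $\theta_i$ times the symmetric tent
function of height $2n$, whose integral is $1$. Then
\[
B(Q\chi,Q\chi)=0,\qquad\|\dot\chi\|_{L^2}=4n^2 .
\]

\emph{Step 1: rescaling.} Let $\mathsf b$ be a path on $[0,1]$. For
$s\in[\frac12,1]$ and $z\in[0,1]$ put $\lambda=s^2\delta_0$, and drive the Galerkin
system on $[0,\lambda]$ by
\begin{equation}\label{e:path}
w_{\lambda u}=s\sqrt{\delta_0}\,\mathsf b_u+z\delta_0^2\lambda^{-1}\chi_u,
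\qquad0\le u\le1 .
\end{equation}
Set $y_u=\omega^M_{\lambda u}-z\delta_0^2\lambda^{-1}Q\chi_u$ and
$\hat U_u=U_{\lambda u}$. Since $B(Q\chi,Q\chi)=0$, equations \eqref{e:v} and
\eqref{e:U} become
\begin{align*}
y_u&=\pi_Mx+s\sqrt{\delta_0}\,Q\mathsf b_u-\int_0^u\Big(s^2\delta_0\big[Ay+\pi_MB(y,y)\big]
+z\delta_0^2\big[AQ\chi+\pi_M\tilde B(Q\chi,y)\big]\Big)du',\\
\partial_u\hat U&=\hat U\Big(s^2\delta_0\big[A+\pi_M\tilde B(y,\cdot)\big]
+z\delta_0^2\,\pi_M\tilde B(Q\chi,\cdot)\Big),\qquad\hat U_0=Id .
\end{align*}
These equations are polynomial in $(s,z)$, so they make sense for complex $s$ and
$z$. Let $\|\mathsf b\|_{[0,1]}\le1$ and $|s|,|z|<6$. By \eqref{e:op}, as long as
$|y|_0\le2R$, the integrand in the first equation and the coefficient in the
second are $O(M^{-8})$. Hence, for large $N$, the solution exists on $[0,1]$, is
holomorphic in $(s,z)$, and satisfies $\|\hat U\|\le2$. Therefore
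\[
F_{\mathsf b}(s,z)=\Ll\hat U_1g_{j_0},\psi\Rr
\]
is holomorphic on $\{|s|,|z|<6\}$ and bounded by $4\max_j\|g_j\|$.

\emph{Step 2: the value at $s=0$.} At $s=0$ we have
\[
F_{\mathsf b}(0,z)=\big\Ll e^{z\delta_0^2\theta_1L_{j_1}}\cdots
e^{z\delta_0^2\theta_nL_{j_n}}g_{j_0},\psi\big\Rr ,
\]
which does not depend on $\mathsf b$. Its coefficient of $z^n$ is a homogeneous
polynomial of degree $n$ in $\theta$. Multiply this coefficient by
$\theta_1\cdots\theta_n$ and average over all signs. Only the monomial
$\theta_1\cdots\theta_n$ survives, and the average equals
$\delta_0^{2n}\Ll L_{j_1}\cdots L_{j_n}g_{j_0},\psi\Rr$. By Lemma \ref{l:word} and
Cauchy's estimate, we can fix $\theta$ and a point $z_*$ with $|z_*|=1$ such that
\[
|F_{\mathsf b}(0,z_*)|\ge N^{-CN}.
\]

\emph{Step 3: back to Brownian paths.} Apply Lemma \ref{l:remez} to
$F_{\mathsf b}(\cdot,z_*)$, divided by its upper bound. We get
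$|F_{\mathsf b}(s,z_*)|\ge N^{-C'N}$ on a subset of $[\frac12,1]$ of measure at
least $\frac14$. For each $s$ in this subset, apply the lemma to
$F_{\mathsf b}(s,\cdot)$. It follows that
\[
|F_{\mathsf b}(s,z)|\ge a:=N^{-C_1N}
\]
on a subset of $[\frac12,1]\times[0,1]$ of measure at least $\frac3{16}$. Now let
$\mathsf b$ be a Brownian motion. By Fubini's theorem there is a deterministic
point $(s,z)$ in this rectangle with
\[
\PP\big(\|\mathsf b\|_{[0,1]}\le1,\ |F_{\mathsf b}(s,z)|\ge a\big)\ge
p_1:=\tfrac38\,\PP(\|\mathsf b\|_{[0,1]}\le1).
\]
For this point, the path \eqref{e:path} has the law of $W+h$ on $[0,\lambda]$,
where $h$ is deterministic and
\[
\|\dot h\|_{L^2}^2=16z^2n^4\delta_0^4\lambda^{-3}\le2^{10}n^4\delta_0\le1 .
\]
The Cameron--Martin formula and the Cauchy--Schwarz inequality give
$\PP(W+h\in\Gamma)^2\le e\,\PP(W\in\Gamma)$ for every Borel set $\Gamma$. Hence
$\PP(|\Ll U_\lambda g_{j_0},\psi\Rr|\ge a)\ge p_1^2/e=:p_0$.
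\end{proof}

\begin{proof}[Proof of Lemma \ref{l:mal}]
Let $\Omega_t=\{\|W\|_{[0,t]}\le1\}$. For $t\le\delta$, on $\Omega_t$, Lemma
\ref{l:local} and \eqref{e:op} give
\begin{equation}\label{e:near}
|\omega^M_t|_0\le C_R,\qquad\|J_t-Id\|+\|U_t-Id\|\le CM^{-5},\qquad
\|\partial_tU_t\|\le CM^2 .
\end{equation}
Take $a=N^{-C_1N}$ and $p_0$ from Proposition \ref{p:one}, with $C_R$ in place of
$R$. Let
\[
\mathcal C=\{\psi\in H^M:\ \|\psi\|=1,\ \|\pi_N\psi\|\ge2M^{-2}\}.
\]

Fix $\psi\in\mathcal C$, and put $s_i=i\delta_0$ for $0\le i<M^3$. On
$\Omega_{s_i}$, the vector $U_{s_i}^*\psi$ satisfies the hypotheses of Proposition
\ref{p:one}, by \eqref{e:near}. Moreover $U_{s_i+t}=U_{s_i}U^{(i)}_t$, where
$U^{(i)}$ is the inverse Jacobian of the system restarted at time $s_i$.
Conditioning successively at the times $s_i$, we obtain
\[
\PP\Big(\Omega_\delta\cap\Big\{\max_j\sup_{t\le\delta}|\Ll U_tg_j,\psi\Rr|<a\Big\}\Big)
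\le(1-p_0)^{N^6}.
\]
Since $\dim H^M\le9N^4$, the set $\mathcal C$ contains a net of mesh
$a/(4\max_j\|g_j\|)$ with at most $\exp(CN^5\log N)$ points. So on
$\Omega_\delta$, outside an event of probability at most $e^{-N}$,
\begin{equation}\label{e:all}
\max_j\sup_{t\le\delta}|\Ll U_tg_j,\psi\Rr|\ge a/2\qquad
\text{for all }\psi\in\mathcal C .
\end{equation}

Assume \eqref{e:all}, and let $p=\lceil1/a\rceil$. It is enough to check
\eqref{e:mal} for unit vectors $\varphi$ with $\|\pi_N\varphi\|>4M^{-2}$. For these,
\eqref{e:near} shows that $\|J_\delta^*\varphi\|\ge\frac12$ and that
$\psi=J_\delta^*\varphi/\|J_\delta^*\varphi\|$ lies in $\mathcal C$. By \eqref{e:all}
and the last bound in \eqref{e:near}, there are $j\in\cZ$ and one of the $p$
intervals on which $\Ll U_tg_j,\psi\Rr$ has constant sign and modulus at least
$a/4$. Let $h\in E_p$ be the unit vector whose derivative is supported on this
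interval and in the coordinate $j$. By \eqref{e:A},
\[
\Ll\cM\varphi,\varphi\Rr\ge\Ll\cA h,\varphi\Rr^2\ge\frac{a^2\delta}{64p}.
\]
Thus \eqref{e:mal} holds as soon as $K\ge64p/(a^2\delta)$, and this is true for
$K=N^{C_2N}$ with $C_2$ large.
\end{proof}

\section{Proof of the main theorems}\label{s:proof}

\subsection{Proof of Theorem \ref{t:weak}}
(1) Let $R=R_1+\nu'T$ and $\cK=\{g\in H:|g|_R\le\frac18\}$. By Fatou's lemma, $\cK$
is closed in $H$ even for the norm $\|\cdot\|$. Choose $\eta>0$ so that Proposition
\ref{p:small} holds for both $R$ and $R+\nu'T$, and so that $|Qw_T|_R\le\frac1{16}$
whenever $|w_T|\le\eta$.

Let $\|w\|_{[0,T]}\le\eta$. For $x=0$, Proposition \ref{p:small} with $t_0=0$ gives
$|v_T|_R\le\frac1{16}$, so $S_T(0,w)\in\cK$. For $x=\e f$ we claim that
$S_T(x,w)\notin\cK$. Otherwise $|v_T|_R\le\frac14$, and Proposition \ref{p:small}
with $t_0=T$ would give $|\e f|_{R_1}<\infty$.

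For an arbitrary path $w$, \eqref{e:L2} and the closedness of $\cK$ now show that
\[
\limsup_{\e\downarrow0}\mathbf 1_{\cK}(S_T(\e f,w))\le
\mathbf 1_{\cK}(S_T(0,w))-\mathbf 1_{\{\|w\|_{[0,T]}\le\eta\}} .
\]
By Fatou's lemma,
\[
\limsup_{\e\downarrow0}P_T(\e f,\cK)\le P_T(0,\cK)-\PP(\|W\|_{[0,T]}\le\eta),
\]
and the last probability is positive.

(2) Each $G^b$ is a countable union of closed sets, and $G^b$ decreases with $b$.
So the sets $H_\beta$ are Borel and disjoint. The set $H_\beta$ contains
$\sum_ke^{-|k|^\beta}e_k$ and is stable under adding trigonometric polynomials, so
it is dense.

Let $x\in H_\beta$ with $\beta>\alpha$. By Theorem \ref{t:gev}(1),
$S_t(x,w)\in G^b$ for all $b<\beta$. If $S_t(x,w)\in G^b$ for some $b>\beta$, then
Theorem \ref{t:gev}(2), with any $\beta'\in(\alpha,\beta)$, gives $x\in G^b$. This is
a contradiction, so $S_t(x,w)\in H_\beta$.

Hence $P_t\mathbf 1_{H_\beta}$ equals $1$ on the dense set $H_\beta$, and $0$ on the
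dense set $H_{\tilde\beta}$ for any other $\tilde\beta\in(\alpha,1]$. Finally,
$\mu(H_\beta)=0$ for all but countably many $\beta$, whereas $P_t(x,H_\beta)=1$ for
$x\in H_\beta$. \qed

\subsection{Proof of Theorem \ref{t:strong}}
We first prove the continuity. Fix $x\in H$, $t>0$ and $\eta>0$, and write
$\omega_s=S_s(x,W)$ and $\Omega_s=\{\|W\|_{[0,s]}\le1\}$. By Lemma \ref{l:local} we
can find $t_0\le t/2$, $r\in(0,1]$ and $R\ge1$ with the following properties:
\begin{itemize}
\item $\PP(\Omega_{2t_0})\ge1-\eta$;
\item $|\omega_s|_r\le R$ on $\Omega_s$, for $t_0\le s\le2t_0$;
\item $|S_{t_0}(y,W)-\omega_{t_0}|_0\le R|y-x|_0$ on $\Omega_{t_0}$, for
$|y-x|_0\le\frac12$.
\end{itemize}
Take $N_0$ and $C_*$ from Theorem \ref{t:step}, and put
$q_N=\lceil C_*\log_2(e(N+1))\rceil$. Then
\begin{equation}\label{e:q}
2^{-q_N}N^{-C_*N}\le(N+1)^{-C_*(N+1)} .
\end{equation}
Condition (D2) gives $\sum_Nq_N\tau_N<\infty$. So we can choose $N_1\ge N_0$ with
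\[
\sum_{N\ge N_1}q_N\tau_N\le t_0,\qquad3\sum_{N\ge N_1}q_Ne^{-N}\le\eta .
\]
Let $N(0),N(1),\dots$ be the nondecreasing sequence in which each $N\ge N_1$ occurs
$q_N$ times. Put
\[
s_0=t_0,\qquad s_{i+1}=s_i+\tau_{N(i)},\qquad s_*=\lim_is_i\le2t_0,\qquad
\e_i=2^{-i}N_1^{-C_*N_1}.
\]
By \eqref{e:q}, $\e_i\le N(i)^{-C_*N(i)}$ for all $i$.

Let $\phi:H\to[0,1]$ be Lipschitz for the norm $\|\cdot\|$. By \eqref{e:L2}, the
functions $\phi^i=P_{s_*-s_i}\phi$ are continuous. Define
\[
a_i=\E\big[\mathbf 1_{\Omega_{s_i}}\,\phi^i_{\e_i}(\omega_{s_i})\big].
\]
If $|y-x|_0\le\e_0/R$, then $P_{s_*}\phi(y)=\E\,\phi^0(S_{t_0}(y,W))\ge a_0$. Since
$\phi^i=P_{\tau_{N(i)}}\phi^{i+1}$, Theorem \ref{t:step} and the Markov property give
\[
a_i\ge a_{i+1}-3e^{-N(i)} .
\]
By the mild formula \eqref{e:mild} below, $P_s\phi(y')\to\phi(y'')$ whenever $s\to0$
and $|y'-y''|_0\to0$. Therefore $\phi^i_{\e_i}(\omega_{s_i})\to\phi(\omega_{s_*})$, and
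Fatou's lemma gives $\liminf_ia_i\ge P_{s_*}\phi(x)-\eta$. Altogether,
\[
P_{s_*}\phi(x)-P_{s_*}\phi(y)\le2\eta\qquad\text{whenever }|y-x|_0\le\e_0/R .
\]
The numbers $s_*$ and $\e_0$ do not depend on $\phi$. The supremum of the left side
over all such $\phi$ is the total variation distance, because the norm
$\|\cdot\|$ generates the Borel $\sigma$-algebra of $H$. This distance is
nonincreasing in time and $s_*\le t$. Hence
$\|P_t(x,\cdot)-P_t(y,\cdot)\|_{\var}\le2\eta$, which proves the continuity.

\smallskip
For \eqref{e:mix} we use Harris' theorem in the following form
(\cite[Theorem 1.5]{HMS11}). Let $V\ge0$ be continuous with
$P_tV\le Ce^{-ct}V+C$. Suppose that for every $K$ there are $T,p>0$ such that
$\|P_T(x,\cdot)-P_T(y,\cdot)\|_{\var}\le1-p$ whenever $V(x),V(y)\le K$. Then there is
a unique invariant measure, and $P_t(x,\cdot)$ converges to it in total variation
with a bound $C'e^{-c't}(1+V(x))$.

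By It\^o's formula, $V(x)=\|x\|^2$ satisfies the first hypothesis. For the second
we argue as in \cite{Od07} and \cite{ADX12}, coupling two solutions near the
origin. By the continuity just proved, there is $\e>0$ such that
\[
\|P_1(y,\cdot)-P_1(0,\cdot)\|_{\var}\le\tfrac14\qquad\text{for }|y|_0\le\e .
\]
Let $V(x)\le K$ and $\|w\|_{[0,T]}\le\eta$, with $\eta$ small. If $T=T(K,\eta)$ is
large, \eqref{e:en0} gives $\|v\|^2\le C\eta\le1$ on $[T-2,T]$. Here and below $C$
is independent of $K$, $T$ and $\eta$. Since $\|v\|_1^3\le\|v\|\,\|v\|_{3/2}^2$,
\eqref{e:en1} shows that $Y=\|v\|_1^2$ satisfies $Y'+Y^{3/2}\le C$ on this
interval. Hence $Y(T-1)\le C$, and then $\int_{T-1}^T\|v\|_{3/2}^2\le C$.

Let $t_1$ be the time in Lemma \ref{l:local} for $R=1$. There is $s\in[T-t_1,T]$
with $\|v_s\|_{3/2}\le C$, and so
\[
|v_s|_0\le C\|v_s\|^{1/6}\|v_s\|_{3/2}^{5/6}\le C\eta^{1/12}.
\]
By \eqref{e:loc1}, $|S_T(x,w)|_0\le C\eta^{1/12}\le\e$ if $\eta$ is small enough.
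Driving two solutions by the same noise up to time $T$, we conclude that
\[
\|P_{T+1}(x,\cdot)-P_{T+1}(y,\cdot)\|_{\var}\le1-\tfrac12\PP(\|W\|_{[0,T]}\le\eta)
\]
whenever $V(x),V(y)\le K$. This completes the proof. \qed

\subsection{Proof of Theorem \ref{t:main}}
If $1<\alpha\le2$, then (D2) holds, and Theorem \ref{t:strong} gives (2). Clearly
(2) implies (1). If $\alpha\le1$, Theorem \ref{t:weak}(1) with
$f=\sum_ke^{-|k|}e_k$ shows that for every $T>0$ some function
$P_T\mathbf 1_{\cK}$ is discontinuous at $0$. So (1) implies (3). \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{l:chain}}\label{ss:chain}
Under Assumption \ref{a:Q}, every $k\in\Z^2_*$ is the endpoint of some chain. This
is proved in \cite[Section 4]{HM06}, where it is written as
$\cZ_\infty=\Z^2\setminus\{0\}$. It settles the lemma for bounded $k$. It remains to
show that every large $k$ can be reached in at most two admissible steps from a
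point of length at most $|k|-c$, for a fixed $c>0$.

For large $k$, the step from $k-j$ to $k$ is admissible as soon as $j\in\cZ$ is not
parallel to $k$. Since $\cZ$ is symmetric and spans $\R^2$, there are $c>0$,
independent of $k$, and $j\in\cZ$ with $j\cdot k\ge2c|k|$. If $j$ is not parallel to
$k$, we use $|k-j|\le|k|-c$. Otherwise choose $j'\in\cZ$ not parallel to $k$, with
$j'\cdot k\ge0$. Then $k-j'$ is not parallel to $j$, so both steps
$k-j'-j\to k-j'\to k$ are admissible. Moreover
$|k-j'-j|^2\le|k|^2-4c|k|+C$, which gives $|k-j'-j|\le|k|-c$. \qed

\subsection{Proof of the technical lemmas}\label{ss:tech}

\begin{proof}[Proof of Lemma \ref{l:energy}]
Multiply \eqref{e:v} by $v$, and use $\Ll B(\omega,v),v\Rr=0$,
$\|AQw\|\le C\eta$ and $\|B(\omega,Qw)\|\le C\eta\|\omega\|$. This gives
\eqref{e:en0}. Next multiply by $-\Delta v$. An integration by parts gives
\[
|\Ll B(\omega,v),\Delta v\Rr|\le C\|\omega\|\,\|\nabla v\|_{L^4}^2
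\le C\|\omega\|\,\|v\|_{3/2}^2 ,
\]
and the terms containing $Qw$ are bounded by $C(K)(1+\|v\|_1^2)$. Since
$m(\rho)/\rho\to\infty$, for every $L$ we have
$\Ll Av,-\Delta v\Rr\ge L\|v\|_{3/2}^2-C(L)\|v\|^2$. Choosing $L$ large gives
\eqref{e:en1}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:local}]
As $m$ is nondecreasing,
$\rho e^{-sm(\rho)/2}\le1+\int_1^\infty e^{-sm(\rho')/2}d\rho'$. The right side is
integrable in $s$ over $(0,1)$, because $\int_1^\infty d\rho/m(\rho)<\infty$. Hence
$\vartheta(t)\to0$.

The mild form of \eqref{e:v} is
\begin{equation}\label{e:mild}
\omega_t=e^{-tA}x+Qw_t-\int_0^tAe^{-(t-s)A}Qw_s\,ds
-\int_0^te^{-(t-s)A}B(\omega_s,\omega_s)\,ds .
\end{equation}
By \eqref{e:b} and $c_0\rho\le m(\rho)/2$,
\[
|e^{-(t-s)A}B(f,g)|_{r+c_0t}\le
\Big(\sup_{\rho\ge1}\rho e^{-(t-s)m(\rho)/2}\Big)|f|_{r+c_0s}\,|g|_{r+c_0s}.
\]
So, in the norm $\sup_{s\le t}|\omega_s|_{r+c_0s}$, the last term of \eqref{e:mild}
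comes from a bilinear map of norm at most $\vartheta(t)$. The other terms are
bounded by $|x|_r+C\|w\|_{[0,t]}\le L:=2R+3C$. Choose $t_R$ with
$8L\vartheta(t_R)\le1$. Then the Picard iteration converges uniformly in the ball of
radius $2L$, for complex data as well, and its limit is holomorphic. The same
argument applies to $S^M_t$. This gives \eqref{e:loc1}, and differentiating
\eqref{e:mild} in $x$ gives \eqref{e:loc3}. Finally, subtracting the two mild
equations,
\[
\sup_{s\le t}|\omega_s-\omega^M_s|_0\le\sup_{s\le t}|(Id-\pi_M)\omega_s|_0
+4L\vartheta(t)\sup_{s\le t}|\omega_s-\omega^M_s|_0 .
\]
The first term on the right is at most $2Le^{-rM}$, which proves \eqref{e:loc2}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:comm}]
Let $qv$ be the real function with coefficients $q(k)v_k$. Since
$\Ll B(f,qv),qv\Rr=0$, the sum to be estimated equals
\[
\sum_{j+l=k}b(j,l)\big(q(k)-q(l)\big)f_jv_l\,q(k)\bar v_k .
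\]
Suppose first that $|j|\le|l|/2$. By concavity,
$|\Phi(|k|)-\Phi(|l|)|\le2\Phi(|l|)|j|/|l|$ and $\Phi(|l|)\le2\Phi(|k|)$. Together with
subadditivity and $|b(j,l)|\le|l|/|j|$, this gives
\[
|b(j,l)|\,|q(k)-q(l)|\le Ce^{\Phi(|j|)}q(l)(1+\Phi(|l|))^{1/2}(1+\Phi(|k|))^{1/2}.
\]
If $|j|>|l|/2$, then $|b(j,l)|\le2$ and $q(k)+q(l)\le Cq(j)e^{\Phi(|l|)}$. Young's
inequality for convolutions, applied to the two regions, gives the two terms of
the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:shift}]
Write $W=W^\perp+\zeta$, where $\zeta$ is a standard Gaussian vector in $E_p$,
independent of $W^\perp$, and fix $W^\perp$. The set of $\zeta$ with
$W^\perp+\zeta\in\mathcal O$ is open and convex. On it the map
$\Psi(\zeta)=\zeta+h(W^\perp+\zeta)$ is injective, since $a<1$, and
$\det D\Psi\ge1-adp$. The ratio of the Gaussian densities at $\Psi(\zeta)$ and at
$\zeta$ is at least $1-a\|\zeta\|_E-a^2$. By the change of variables formula,
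\[
\E F(W)\ge\E\Big[\mathbf 1_{\mathcal O}(W)F(W+h(W))
\big(1-adp-a\|\zeta\|_E-a^2\big)\Big].
\]
Since $\E\|\zeta\|_E\le dp$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:remez}]
Suppose that $|f|\le\sigma\le1$ on a closed set $\Gamma\subset[0,1]$ of measure at
least $\frac14$. For $n\ge1$ choose points $x_0<\dots<x_n$ in $\Gamma$ with
$x_{i+1}-x_i\ge1/(4n)$, and let $\Pi$ be the Lagrange polynomial of $f$ at these
points. On the unit disc,
\[
|\Pi|\le\sigma\sum_{i=0}^n\frac{2^n(4n)^n}{i!\,(n-i)!}\le44^n\sigma .
\]
Hermite's formula on the circle of radius $5$ gives $|f-\Pi|\le2^{-n}$ on the unit
disc. Choosing $n$ with $88^n$ comparable to $1/\sigma$, we obtain
$a\le C\sigma^{1/b}$, where $b=\log88/\log2$. This is impossible for $\sigma=ca^b$
when $c$ is small.
\end{proof}

\end{document}
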